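\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Span}{\operatorname{span}}

\title{Non-characteristic Boundaries and NTA Domains\\ in Carnot--Carath\'eodory Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Capogna and Garofalo developed a boundary theory for sub-Laplacians on non-tangentially accessible (NTA) domains. In Carnot groups of step two every smooth bounded domain is NTA. This fails in higher step, and the existence of bounded NTA domains in a general Carnot group has remained open. We show that in every Carnot group, every bounded domain can be approximated from inside and outside by smooth NTA domains. If the rank is at least three, these can be chosen without characteristic points. The main step is a flexibility theorem: the isotopy class of a bracket generating plane field of rank at least three is \(C^0\)-dense in its homotopy class. For such plane fields, this also determines which compact submanifolds are isotopic to transverse ones.
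\end{abstract}

\section{Introduction}

In \cite{CG98}, Capogna and Garofalo extended the potential theory of Jerison and Kenig \cite{JK82} to sub-Laplacians. Their results, which include the doubling of harmonic measure and the boundary Harnack principle, hold on domains that are NTA for the Carnot--Carath\'eodory metric. Their work left open whether every Carnot group contains such a domain. We prove that it does, that the domain can be taken smooth, and that it can be placed between any compact set and any connected neighborhood of that set. Our method starts from Street's study of non-characteristic boundaries \cite{Str25}.
\textit{The results for Carnot groups are collected in Section~\ref{Sec::Cors}, which can be read directly after the definitions in Section~\ref{Sec::Defns}.}
The theorem behind them is Theorem~\ref{Thm::Main}.

The difficulty comes from characteristic points, where all horizontal directions are tangent to the boundary. Suppose \(x_1\) and \(z\) are exponential coordinates of weights \(1\) and \(3\) on a Carnot group. The smooth set \(\{z+x_1^2<0\}\) meets \(B(0,r)\) only where \(|x_1|\lesssim r^{3/2}\), so it is not NTA. Characteristic points are often forced by topology, and then no \(C^1\)-small perturbation removes them. The closest earlier results that we know are the following.
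\begin{itemize}
\item Examples of NTA domains were given by Capogna and Garofalo \cite{CG98} and Greshnov \cite{Gre01}. Monti and Morbidelli \cite{MM05} proved that all \(C^{1,1}\) domains in groups of step two are NTA, and gave a criterion for the John property in step three.
\item Smooth domains without characteristic points are well behaved in every step \cite{KN65,MM02,Str25}. The standard bounded example is a solid torus in a Heisenberg group; see \cite{BGM22}.
\item Rajala \cite{Raj21} approximated domains in doubling quasiconvex metric spaces by uniform domains. His theorem gives neither a smooth boundary nor the exterior corkscrew condition.
\end{itemize}

Removing characteristic points is a case of a problem in differential topology: make a submanifold transverse to a bracket generating plane field. For \emph{maps}, an \(h\)-principle was stated by Gromov \cite{Gro86}, and proved in increasing generality in \cite{EM02,dPS,Bho24}. It does not give embeddings, since in low codimension self-intersections survive perturbation. For embeddings, the results we know concern transverse knots \cite{EM02,MAdP} and tori in Engel manifolds \cite{Gom}. A domain requires an embedding of codimension one.

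Let \(D\) be a bracket generating plane field of rank at least three. We show:
\begin{itemize}
\item Every plane field joined to \(D\) by a compactly supported homotopy is a uniform limit of pullbacks of \(D\) by \(C^0\)-small isotopies (Theorem~\ref{Thm::Main}).
\item A compact submanifold, of any dimension, can be isotoped to be transverse to \(D\) if and only if there is no homotopy obstruction (Corollary~\ref{Cor::Transverse}).
\item In dimension at least four, a smooth domain can be approximated by non-characteristic ones whenever \(D\) has a nowhere zero section along its boundary (Theorem~\ref{Thm::Domains}).
\end{itemize}
For Carnot groups of any rank and step we obtain:
\begin{itemize}
\item Every bounded domain can be approximated by smooth NTA domains (Corollary~\ref{Cor::NTA}).
\item Every point has a basis of smooth non-characteristic neighborhoods (Corollary~\ref{Cor::Basis}).
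\end{itemize}
Theorem~\ref{Thm::Main} is false in rank two. We do not decide whether approximation by \emph{non-characteristic} domains is possible in groups of rank two and dimension at least four.

\subsection{The importance of non-characteristic hypersurfaces}

We take two ideas from \cite{Str25}. The first is that a non-characteristic hypersurface carries a H\"ormander system of its own. It is obtained by subtracting multiples of one transverse vector field from the other fields and their commutators. Street arranges commutator flows so that they never cross to the wrong side of the hypersurface.

We apply this to all the level sets of an auxiliary function \(t\) at once. Suppose that commutators can be performed inside the level sets. Then a horizontal flow can drift in any direction while \(t\) keeps increasing. Since it crosses each level set only once, its oscillations can be absorbed into a \emph{diffeomorphism} that preserves \(t\). This is why we obtain embeddings. In \cite{Str25} the induced system includes commutators with the transverse field, whose flows leave the level set. In Section~\ref{Sec::Clocks} we show that in rank at least three, \(t\) can be chosen so that these are not needed.

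The second idea is to use the scaling maps of Nagel, Stein, and Wainger \cite{NSW85} to view a boundary, at every small scale, as a uniformly smooth hypersurface at the unit scale. In Section~\ref{Sec::Scaling} we use this to verify the NTA conditions. The argument tolerates characteristic points at which a commutator of length two is transverse. In rank two, we can therefore apply the flexibility theorem to \(D+[D,D]\) in place of \(D\).

\section{Basic definitions}\label{Sec::Defns}

Let \(N\) be a connected smooth manifold of dimension \(n\), without boundary. Uniform distances between maps, vector fields and plane fields refer to an auxiliary Riemannian metric. A \emph{plane field} of rank \(m\) is a smooth subbundle \(D\subseteq TN\) of rank \(m\). It is \emph{bracket generating} if its sections and their iterated commutators span every tangent space. For a diffeomorphism \(\varphi\) we write \(\varphi^*Z=d\varphi^{-1}(Z\circ\varphi)\), and similarly \(\varphi^*D\).

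H\"ormander vector fields \(X_1,\dots,X_r\) on \(N\) define a Carnot--Carath\'eodory distance \(d\), with balls \(B(x,\delta)\). On a Carnot group with Lie algebra \(\mathfrak g=V_1\oplus\dots\oplus V_s\), we take for the \(X_j\) a left-invariant basis of \(V_1\). The \emph{rank} of the group is \(\dim V_1\).

A \emph{smooth domain} is a connected, relatively compact open set \(\Omega=\{f<0\}\), where \(f\) is smooth and \(df\neq0\) on \(\partial\Omega=\{f=0\}\).

\subsection{Non-characteristic points}

\begin{definition}
A submanifold \(S\) is \emph{transverse} to \(D\) if \(T_xS+D_x=T_xN\) for all \(x\in S\). A smooth domain is \emph{non-characteristic} for \(D\) if its boundary is transverse to \(D\). It has \emph{type at most two} for \(X_1,\dots,X_r\) if at each boundary point one of the functions \(X_if\), \([X_i,X_j]f\) is nonzero.
\end{definition}

The last notion is taken from \cite{CG06}.

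\begin{definition}
A smooth function \(t\) on an open set is a \emph{clock} for \(D\) if \(dt|_D\) never vanishes and \(D\cap\ker dt\) is bracket generating on each level set of \(t\).
\end{definition}

At a given point, this condition is witnessed by finitely many commutators. It therefore holds at nearby points too, and on a compact set it is stable under \(C^\infty\)-small changes of \(t\) and \(D\).

\subsection{NTA domains}

\begin{definition}\label{Defn::NTA}
Write \(d_\Omega(p)=d(p,\partial\Omega)\). A relatively compact domain \(\Omega\) is \emph{NTA} if the following hold.
\begin{enumerate}[(i)]
\item (Corkscrews.) There are \(c,\delta_0>0\) such that for \(x\in\partial\Omega\) and \(0<\delta\le\delta_0\), each of \(B(x,\delta)\cap\Omega\) and \(B(x,\delta)\setminus\overline\Omega\) contains a ball of radius \(c\delta\).
\item (Harnack chains.) For every \(C\) there is \(k\) with the following property. If \(p,q\in\Omega\) and \(d(p,q)\le C\min\{d_\Omega(p),d_\Omega(q)\}\), then there are \(p=p_0,p_1,\d,p_k=q\) in \(\Omega\) with \(d(p_i,p_{i+1})<d_\Omega(p_i)/2\).
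\end{enumerate}
\end{definition}

\section{Corollaries for Carnot groups}\label{Sec::Cors}

\noindent\textbf{Assumptions for this section:} \(G\) is a Carnot group of dimension \(n\), \(U\subseteq G\) is connected and open, and \(K\subset U\) is compact and nonempty.

\medskip
We fix a smooth domain \(\Omega_0\) with \(K\subset\Omega_0\Subset U\).

\begin{corollary}\label{Cor::NTA}
There is a smooth NTA domain \(\Omega\) with \(K\subset\Omega\Subset U\).
\end{corollary}
\begin{proof}
By Theorem~\ref{Thm::NTA}, it suffices to find such a domain of type at most two. If the step is at most two, \(\Omega_0\) will do. Otherwise \(n\ge4\), and the left-invariant plane field \(V_1\oplus V_2\) is trivial, bracket generating, and of rank at least three. Apply Theorem~\ref{Thm::Domains} to this plane field.
\end{proof}

For a bounded domain \(O\), taking \(U=O\) gives approximation from inside, and taking \(K=\overline O\) gives approximation from outside.

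\begin{corollary}\label{Cor::NonChar}
If \(G\) has rank at least three, there is a smooth non-characteristic domain \(\Omega\) with \(K\subset\Omega\Subset U\).
\end{corollary}
\begin{proof}
If \(G\) is abelian, take \(\Omega_0\). Otherwise \(n\ge4\), and Theorem~\ref{Thm::Domains} applies to \(V_1\).
\end{proof}

\begin{corollary}\label{Cor::Basis}
Every point of \(G\) has a neighborhood basis consisting of smooth non-characteristic domains.
\end{corollary}
\begin{proof}
By translation and dilation, one such domain suffices. If \(n\le2\), then \(G\) is abelian. If \(n\ge3\), use Theorem~\ref{Thm::Torus}.
\end{proof}

\begin{remark}
Corollary~\ref{Cor::NonChar} fails in the first Heisenberg group. There a closed non-characteristic surface carries a line field, so it is a union of tori. Let \(K\) be a handlebody of genus two and \(U\) a regular neighborhood of \(K\). Some component of \(\partial\Omega\) would map to \(\partial K\) with nonzero degree, which a torus cannot do.
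\end{remark}

\section{Vector fields on level sets}\label{Sec::Clocks}

Throughout this section \(D\) is a bracket generating plane field of rank \(m\), and \(p\in N\).

\begin{proposition}\label{Prop::Clocks}
If \(m\ge3\), there are coordinates \((x_1,\dots,x_m,z)\in\R^m\times\R^{n-m}\) near \(p\) such that each \(x_i\) is a clock for \(D\), and \(dx_1,\dots,dx_m\) restrict to a coframe of \(D\).
\end{proposition}

We first find a horizontal vector field whose flow turns \(D\) through all directions. Results of this kind are known; see \cite{Cor92,Son95,Bho24}. We include a proof of the version we need.

\begin{lemma}\label{Lem::Regular}
Near \(p\) there is a section \(A\) of \(D\) with \(A(p)\neq0\) such that the vectors \(\ad_A^kY(p)\), for \(k\ge0\) and \(Y\) a section of \(D\), span \(T_pN\).
\end{lemma}
\begin{proof}
Choose a function \(h\) with \(h(p)=0\), and a frame \(X_1,\dots,X_m\) of \(D\) with \(X_1h=1\) and \(X_jh=0\) for \(j\ge2\). For a word \(v=(v_1,\dots,v_k)\) in the letters \(1,\dots,m\), possibly empty, and for \(j\ge2\), put
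\[
X_{v,j}=\ad_{X_{v_1}}\cdots\ad_{X_{v_k}}X_j .
\]
These fields annihilate \(h\). By the Jacobi identity, there is \(l\) such that the \(X_{v,j}(p)\) with \(|v|\le l\) span \(\ker dh(p)\).

For functions \(u_1\equiv1,u_2,\dots,u_m\) of one variable, define
\[
S_v(\sigma)=\int_{0<\sigma_1<\dots<\sigma_k<\sigma}u_{v_1}(\sigma_1)\cdots u_{v_k}(\sigma_k)\,d\sigma_1\cdots d\sigma_k,\qquad S_\emptyset=1 .
\]
We claim that there are polynomials \(u_2,\dots,u_m\) for which the \(S_v\), \(|v|\le l\), are linearly independent.

Let \(\mathcal T\) be the tensor algebra on generators \(\omega_1,\dots,\omega_m\), truncated above degree \(l\), and let \(S(\sigma)=\sum_v S_v(\sigma)\omega_{v_1}\cdots\omega_{v_k}\). We need the values of \(S\) to span \(\mathcal T\). For piecewise constant \(u\), these values are products of elements \(\exp(\tau a)\), where \(\tau>0\) and \(a\in\omega_1+\Span(\omega_2,\dots,\omega_m)\). The span of all such products is a subalgebra containing \(1\) and every such \(a\), so it is \(\mathcal T\). Moreover each \(S(\sigma)\) is invertible. Hence, if the values on \([0,T]\) do not span, we can continue \(u\) beyond \(T\) so as to reach a value outside their span. After finitely many steps the values span \(\mathcal T\). This persists when \(u_2,\dots,u_m\) are approximated in \(L^1\) by polynomials, which proves the claim.

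For \(\kappa>0\) let \(A=\sum_iu_i(h/\kappa)X_i\), and put \(F_{v,j}(s)=\big((e^{sA})^*X_{v,j}\big)(p)\). Since \(Ah=1\) and \(X_{v,j}h=0\),
\[
F_{v,j}'(s)=\sum_iu_i(s/\kappa)F_{iv,j}(s).
\]
Iterating gives an identity of Taylor series in \(\sigma\):
\begin{equation}\label{Eqn::Chen}
F_{\emptyset,j}(\kappa\sigma)=\sum_v\kappa^{|v|}S_v(\sigma)X_{v,j}(p).
\end{equation}
For \(|v|\le l\), choose a finite linear combination \(\ell_v\) of Taylor coefficients at \(0\) such that \(\ell_v(S_{v'})=\delta_{vv'}\) for \(|v'|\le l\). Applying \(\ell_v\) to \eqref{Eqn::Chen} shows that \(\Span\{\ad_A^kX_j(p):k\ge0\}\) contains a vector \(X_{v,j}(p)+O(\kappa)\). For small \(\kappa\), these vectors and \(A(p)\) span \(T_pN\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Clocks}]
It suffices to find one clock \(x_1\) near \(p\). Indeed, small perturbations of \(x_1\) are clocks near \(p\), and we can choose \(m-1\) of them whose differentials complete \(dx_1|_{D_p}\) to a basis.

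Take coordinates \((s,y)\in\R\times V\) centered at \(p\), with \(V=\R^{n-1}\), in which the field of Lemma~\ref{Lem::Regular} is \(\partial_s\). Then \(D\) has a frame \(\partial_s,E_2,\dots,E_m\), with \(E_j\) taking values in \(V\). Let \(e_j\in V[[s]]\) be the Taylor series of \(E_j(s,0)\). By Lemma~\ref{Lem::Regular}, the coefficients of \(e_2,\dots,e_m\) span \(V\).

We look for a clock of the form \(t=\xi(y)\), where \(\xi\in V^*\) and \(\xi(e_2(0))\ne0\). The fields induced on its level sets are \(\partial_s\) and
\[
E_j-\frac{\xi(E_j)}{\xi(E_2)}E_2,\qquad 3\le j\le m.
\]
Let \(b_j^\xi\in V[[s]]\) be their Taylor series along \(y=0\), and let \(L_\xi\subseteq\ker\xi\) be the span of all the coefficients of the \(b_j^\xi\). Up to factorials, these coefficients are iterated commutators with \(\partial_s\), evaluated at \(p\). So it suffices to show that \(L_\xi=\ker\xi\) for some \(\xi\).

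Suppose not. On an open set where \(\dim L_\xi\) is maximal, \(L_\xi\) varies smoothly. On a smaller open set we can therefore choose a smooth function \(\lambda(\xi)\in V^*\setminus\R\xi\) annihilating \(L_\xi\). This means that
\begin{equation}\label{Eqn::Prop}
\lambda(\xi)(e_j)=c_\xi\,\xi(e_j)\quad(2\le j\le m),\qquad\text{where }c_\xi=\frac{\lambda(\xi)(e_2)}{\xi(e_2)}\in\R[[s]].
\end{equation}
Fix \(\xi\), and differentiate \eqref{Eqn::Prop} coefficientwise in a direction \(\eta\in V^*\):
\[
(d\lambda_\xi\,\eta)(e_j)=(\partial_\eta c_\xi)\,\xi(e_j)+c_\xi\,\eta(e_j).
\]
Take the combination of the equations \(j=2,3\) that defines \(b=b_3^\xi\). Since \(\xi(b)=0\), we obtain \((d\lambda_\xi\,\eta)(b)=c_\xi\,\eta(b)\) for every \(\eta\). That is, \(Mb=c_\xi b\), where \(M\) is the transpose of \(d\lambda_\xi\), a real matrix independent of \(s\).

Now \(b\neq0\), because \(e_2(0)\) and \(e_3(0)\) are linearly independent. Hence \(\det(M-c_\xi)=0\) in \(\R[[s]]\). A power series that is a root of a nonzero real polynomial is constant, so \(c_\xi\in\R\). By \eqref{Eqn::Prop}, \(\lambda(\xi)-c_\xi\xi\) annihilates all the coefficients of all the \(e_j\). Thus \(\lambda(\xi)=c_\xi\xi\), a contradiction.
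\end{proof}

\section{Isotopies}

\subsection{Main results}

Fix an open set \(O\subseteq N\). For plane fields \(D\) and \(D'\), write \(D\rightsquigarrow D'\) if for every \(\epsilon>0\) there is an isotopy \((\varphi_\tau)_{0\le\tau\le1}\) such that
\begin{itemize}
\item \(\varphi_0=\mathrm{id}\), and the isotopy is compactly supported in \(O\),
\item every \(\varphi_\tau\) is within \(\epsilon\) of the identity in \(C^0\),
\item \(\varphi_1^*D\) is within \(\epsilon\) of \(D'\) in \(C^0\).
\end{itemize}

\begin{theorem}\label{Thm::Main}
Let \((D_\tau)_{0\le\tau\le1}\) be a smooth homotopy of plane fields of rank \(m\ge3\) that is stationary outside a compact subset of \(O\). If \(D_0\) is bracket generating, then \(D_0\rightsquigarrow D_1\).
\end{theorem}

No hypothesis is placed on the commutators of \(D_1\). For instance, it may be a foliation.

\begin{corollary}\label{Cor::Transverse}
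Let \(D\) be bracket generating of rank at least three, and let \(S\subset N\) be a compact embedded submanifold without boundary. The following are equivalent.
\begin{enumerate}[(i)]
\item \(D|_S\) is homotopic, through subbundles of \(TN|_S\), to a subbundle transverse to \(S\).
\item Some ambient isotopy takes \(S\) to a submanifold transverse to \(D\).
\end{enumerate}
When they hold, the isotopy can be chosen arbitrarily \(C^0\)-small and supported in any given neighborhood of \(S\).
\end{corollary}
\begin{proof}
Given (ii), the homotopy \((\varphi_\tau^*D)|_S\) proves (i). Given (i), extend the homotopy to \(N\) so that it is stationary outside a compact subset of the given neighborhood. By Theorem~\ref{Thm::Main}, we can make \(\varphi_1^*D\) transverse to \(S\). This says that \(\varphi_1(S)\) is transverse to \(D\).
\end{proof}

\begin{theorem}\label{Thm::Domains}
Let \(n\ge4\), and let \(D\) be bracket generating of rank at least three. Let \(K\) be compact, \(U\) open, and \(\Omega_0\) a smooth domain with \(K\subset\Omega_0\Subset U\). If \(D\) has a nowhere zero section along \(\partial\Omega_0\), then there is a smooth non-characteristic domain \(\Omega\) with \(K\subset\Omega\Subset U\).
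\end{theorem}

The existence of some such \(\Omega_0\) is also necessary, since the horizontal normal of \(\Omega\) is a nowhere zero section along \(\partial\Omega\).

\begin{remark}
Theorem~\ref{Thm::Main} fails for the standard contact structure on \(\R^3\). A compactly supported homotopy of plane fields can make an unknot transverse with any odd self-linking number. The theorem would then produce a transverse unknot violating Bennequin's inequality \cite{Ben83}.
\end{remark}

We record two formal properties of the relation \(\rightsquigarrow\). It is closed under uniform limits of its right-hand side. It is also transitive. To see this, suppose \(D\rightsquigarrow D'\rightsquigarrow D''\). First choose \(\psi\) with \(\psi^*D'\) close to \(D''\). Then choose \(\varphi\) with \(\varphi^*D\) so close to \(D'\) that \(\psi^*\varphi^*D\) is still close to \(D''\).

\subsection{Isotopies preserving a clock}

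\begin{proposition}\label{Prop::Move}
Let \(t\) be a clock for \(D\) on a chart with coordinates \((t,y)\). Let \(O'\subseteq O\) be open and relatively compact in this chart. Let \(W\) be a vector field compactly supported in \(O'\) with \(Wt=0\). Then
\[
D\rightsquigarrow D'=\{v+dt(v)W:v\in D\}.
\]
\end{proposition}

The oscillating fields in the proof are familiar from control theory \cite{KJ88,Liu97}; see \cite{AC09} for controllability on diffeomorphism groups. What we need is that they are removed by conjugation with small diffeomorphisms.

\begin{proof}
Call a vector field \emph{tangential} if it annihilates \(t\). Let \(\Y_1\) be the space of tangential sections of \(D\) compactly supported in \(O'\), and let
\[
\Y_{k+1}=\Y_k+\Span_\R\{[Y,Z]:Y\in\Y_1,\ Z\in\Y_k\}.
\]
The identity \(f[Y,Z]=[fY,Z]+(Zf)Y\) shows that each \(\Y_k\) is a \(C^\infty(O')\)-module. Since \(t\) is a clock, a partition of unity gives \(W\in\Y_k\) for some \(k\).

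Call a diffeomorphism \(\varphi\) \emph{\(\epsilon\)-small} if it is the end of an isotopy, compactly supported in \(O'\), that preserves \(t\) and satisfies \(|\varphi_\tau-\mathrm{id}|+|\partial_y(\varphi_\tau-\mathrm{id})|<\epsilon\). No bound is imposed on \(\partial_t\varphi_\tau\). Fix a section \(X\) of \(D\) on the chart with \(Xt=1\). Call a vector field \(V\) \emph{attainable} if for every \(\epsilon\) there are an \(\epsilon\)-small \(\varphi\) and a field \(Y\in\Y_1\) with
\[
\sup|\varphi^*(X+Y)-V|<\epsilon.
\]
By the argument that gave transitivity, \(V\) is attainable as soon as, for every \(\epsilon\), it is within \(\epsilon\) of the pullback of an attainable field by an \(\epsilon\)-small diffeomorphism.

Let \(Y,Z\) be tangential and compactly supported in \(O'\), and let \(Vt=1\). For \(\lambda\ge1\) put
\[
V_\lambda=V+\lambda^{1/2}\cos(\lambda t)\,Y+2\lambda^{1/2}\sin(\lambda t)\,Z.
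\]
We claim that there are \(O(\lambda^{-1/2})\)-small diffeomorphisms \(\varphi_\lambda\) with
\begin{equation}\label{Eqn::Conj}
\varphi_\lambda^*V_\lambda=V+[Y,Z]+O(\lambda^{-1/2})\quad\text{uniformly}.
\end{equation}
For a function \(a(t)\), the map \(g(x)=e^{a(t(x))Y}x\) is a diffeomorphism preserving \(t\). If \(a\) is uniformly small, then \(g\) is \(O(\sup|a|)\)-small, and
\[
g^*Y=Y,\qquad g^*Z=Z+a[Y,Z]+O(a^2),\qquad g^*V=V-a'(t)Y+O(|a|).
\]
The error terms are tangential, and their bounds do not involve \(a'\). Take \(g_1=e^{aY}\) with \(a=\lambda^{-1/2}\sin\lambda t\). Then
\[
g_1^*V_\lambda=V+2\lambda^{1/2}\sin(\lambda t)\,Z+(1-\cos2\lambda t)[Y,Z]+O(\lambda^{-1/2}).
\]
Next take \(g_2=e^{bZ}\) with \(b=-2\lambda^{-1/2}\cos\lambda t\). Then
\[
g_2^*g_1^*V_\lambda=V+(1-\cos2\lambda t)[Y,Z]+O(\lambda^{-1/2}).
\]
Finally, \(g_3=e^{c[Y,Z]}\) with \(c=-(2\lambda)^{-1}\sin2\lambda t\) removes the last oscillating term. Earlier errors stay small under these pullbacks because they are tangential. So \(\varphi_\lambda=g_1\circ g_2\circ g_3\) satisfies \eqref{Eqn::Conj}. An isotopy to the identity is obtained by scaling \(a\), \(b\) and \(c\).

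We now show by induction that every field in \(X+\Y_k\) is attainable. This is trivial for \(k=1\). An element of \(X+\Y_{k+1}\) has the form
\[
X+W_0+\sum_{i=1}^q[Y_i,Z_i],\qquad W_0,Z_i\in\Y_k,\quad Y_i\in\Y_1.
\]
Apply \eqref{Eqn::Conj} to the last commutator. The corresponding field \(V_\lambda\) has the same form, with \(q-1\) commutators and a new \(W_0\in\Y_k\). Induction on \(q\) completes the step.

Thus \(X+W\) is attainable. Let \(T_2,\dots,T_m\) be a local frame of \(D\cap\ker dt\). Then \(\varphi^*D\) is spanned by \(\varphi^*(X+Y)\) and the \(\varphi^*T_j\). The first of these is close to \(X+W\). Each \(\varphi^*T_j\) is close to \(T_j\), since only \(y\)-derivatives of \(\varphi\) act on tangential fields. Finally, \(X+W,T_2,\dots,T_m\) is a frame of \(D'\).
\end{proof}

\subsection{Proof of Theorem \ref{Thm::Main}}

We may assume \(m<n\). Choose compact sets \(L\subset\operatorname{Int}L'\) and \(L'\subset O\) such that the homotopy is stationary outside \(L\). Let \(\mathcal P\) be the space of plane fields that equal \(D_0\) outside \(L'\), with the \(C^\infty\) topology.

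\begin{lemma}\label{Lem::Local}
Every bracket generating \(D\in\mathcal P\) has a neighborhood \(\mathcal U\subseteq\mathcal P\) such that \(D'\rightsquigarrow D''\) for all \(D',D''\in\mathcal U\).
\end{lemma}
\begin{proof}
Cover \(L'\) by finitely many open sets \(O_\alpha\subseteq O\), each relatively compact in a chart given by Proposition~\ref{Prop::Clocks}. For every plane field sufficiently \(C^\infty\)-close to \(D\), the conclusions of that proposition still hold near each \(\overline{O_\alpha}\).

Write \(D'\) and \(D''\) as graphs over \(D\) of bundle maps \(\sigma',\sigma'':D\to D^\perp\). Split \(\sigma''-\sigma'\) by a fixed partition of unity subordinate to the \(O_\alpha\). This joins \(D'\) to \(D''\) by a finite chain of plane fields, all \(C^\infty\)-close to \(D\), in which consecutive members differ only on a compact subset of a single \(O_\alpha\).

In that chart, two consecutive members have frames
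\[
\partial_{x_i}+a_i\cdot\partial_z\qquad\text{and}\qquad\partial_{x_i}+\tilde a_i\cdot\partial_z,\qquad1\le i\le m.
\]
Replace the \(a_i\) by the \(\tilde a_i\) one at a time. The intermediate plane fields remain \(C^\infty\)-close to \(D\). The \(i\)th replacement is the operation of Proposition~\ref{Prop::Move}, with \(t=x_i\) and \(W=(\tilde a_i-a_i)\cdot\partial_z\). The lemma follows by transitivity.
\end{proof}

The next lemma is a standard genericity argument; compare \cite{Lob70}.

\begin{lemma}\label{Lem::Generic}
The homotopy \(D_\tau\) can be approximated by smooth paths in \(\mathcal P\) that start at \(D_0\) and consist of bracket generating plane fields.
\end{lemma}
\begin{proof}
Let \(\mathcal B_l\) be the set of \(l\)-jets of plane fields whose commutators of length at most \(l+1\) fail to span. Write a plane field locally as the span of \(X_i=\partial_{x_i}+a_i\cdot\partial_z\). Then \(\mathcal B_l\) is defined by polynomial equations in the jets of the \(a_i\). On \(\mathcal B_l\), the \((n-m)\times l\) matrix with columns \(\ad_{X_1}^jX_2\), \(1\le j\le l\), has rank less than \(n-m\).

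The \(j\)th column equals \(\partial_{x_1}^ja_2\) plus terms that do not involve \(\partial_{x_1}^ia_2\) for any \(i\ge j\). So, with the other jet coordinates fixed, the map from \((\partial_{x_1}^ja_2)_{1\le j\le l}\) to this matrix is a diffeomorphism. Hence \(\mathcal B_l\) is locally a finite union of submanifolds of codimension at least \(l-(n-m)+1\). Take \(l\) so large that this exceeds \(n+1\).

The plane field \(D_\tau\) is already bracket generating outside \(L\), and it is so everywhere for \(\tau\le\tau_0\), for some \(\tau_0>0\). By Thom's transversality theorem, an arbitrarily small perturbation supported in \(L'\times[\tau_0/2,1]\) makes its \(l\)-jet avoid \(\mathcal B_l\) on \(L\times[\tau_0,1]\). On the rest of this support, the bracket generating condition survives by openness.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{Thm::Main}]
Let \(\widetilde D_\tau\) be a path given by Lemma~\ref{Lem::Generic}. Cover it by finitely many neighborhoods from Lemma~\ref{Lem::Local}. By transitivity, \(D_0\rightsquigarrow\widetilde D_1\). Since \(\widetilde D_1\) is arbitrarily close to \(D_1\), we get \(D_0\rightsquigarrow D_1\).
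\end{proof}

\subsection{Proof of Theorem \ref{Thm::Domains}}

Extend the given section to a nowhere zero section \(X\) of \(D\) near \(\partial\Omega_0\). Let \(\Sigma\) be a component of \(\partial\Omega_0\), with outer normal \(\nu\). Both \(X\) and \(\nu\) are nowhere zero sections of \(TN|_\Sigma\cong T\Sigma\oplus\R\). Since \(\Sigma\) is connected and of dimension \(n-1\), the only obstruction to a homotopy between them is an integer \(k(\Sigma)\). It is the signed number of points at which they point in opposite directions.

We can change \(k(\Sigma)\) by \(\pm1\) as follows. Work in a small chart contained in \(U\), centered on \(\Sigma\), in which \(X\) is constant. Replace \(\Omega_0\) by its boundary connected sum with a small copy of \(S^a\times B^{n-a}\) lying outside \(\Omega_0\), where \(a\in\{1,2\}\). Because \(n\ge4\), the boundary \(S^a\times S^{n-a-1}\) is connected, so \(\Sigma\) remains connected.

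The change in \(k\) is local, so we may compute it for a compact region in \(\R^n\) with \(X\) constant. There \(k\) is, up to a fixed sign, the degree of the Gauss map. By Hopf's theorem this is the Euler characteristic of the region. It changes by \(\chi(S^a)-1\), which is \(-1\) for \(a=1\) and \(+1\) for \(a=2\).

After finitely many such changes we have a smooth domain \(\Omega_1\), with \(K\subset\Omega_1\Subset U\), along whose boundary \(X\) is homotopic to \(\nu\) through nowhere zero fields. Lift this homotopy to a homotopy of \(m\)-plane fields containing the moving vector and starting at \(D\). The final plane field contains \(\nu\), so it is transverse to \(\partial\Omega_1\). Apply Corollary~\ref{Cor::Transverse} to \(\partial\Omega_1\), with an isotopy supported in \(U\setminus K\), and take \(\Omega=\varphi_1(\Omega_1)\). \qed

\section{Scaling}\label{Sec::Scaling}

Let \(X_1,\dots,X_r\) be H\"ormander vector fields on \(N\). We write \(B^n(u,\eta)\) for Euclidean balls.

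\subsection{The unit scale}

We use the following form of the scaling theorem. It goes back to \cite{NSW85}; see also \cite{SS18}. Parts (a) and (b) are the boundaryless case of the scaling theorem of \cite[Section 5]{Str25}, with all formal degrees equal to one. Part (c) follows from (b) by the quantitative equivalence of topologies in the same section.

\begin{theorem}\label{Thm::Scaling}
Let \(L\subset N\) be compact. There is \(\delta_0\in(0,1]\) such that for \(x\in L\) and \(0<\delta\le\delta_0\) there is a smooth chart \(\Psi=\Psi_{x,\delta}:B^n(0,1)\to N\) with the following properties, all uniform in \(x\) and \(\delta\).
\begin{enumerate}[(a)]
\item \(\Psi(0)=x\), and the image of \(\Psi\) lies in \(B(x,\delta)\).
\item The fields \(W_j=\Psi^*(\delta X_j)\) have all derivatives bounded. At each point, some \(n\) of their commutators of bounded length have determinant bounded away from zero.
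\item For each \(\eta\in(0,1/4)\) there is \(\eta'>0\) such that, for \(|u|\le1/2\),
\[
\Psi(B^n(u,\eta'))\subseteq B(\Psi(u),\eta\delta),\qquad B(\Psi(u),\eta'\delta)\subseteq\Psi(B^n(u,\eta)).
\]
\end{enumerate}
\end{theorem}

\subsection{Domains of type at most two}

For groups of step two the next result is contained in \cite{MM05}. The non-characteristic case is treated in \cite{MM02}.

\begin{theorem}\label{Thm::NTA}
A smooth domain of type at most two is NTA.
\end{theorem}
\begin{proof}
Let \(\Omega=\{f<0\}\), and apply Theorem~\ref{Thm::Scaling} with \(L=\partial\Omega\). Constants below do not depend on \(x\in\partial\Omega\) or on small \(\delta\). Put
\[
\mu=\delta\max_j|X_jf(x)|+\delta^2,\qquad F=\mu^{-1}f\circ\Psi_{x,\delta}.
\]
On \(B(x,\delta)\) we have \(\delta|X_jf|\lesssim\mu\). Every product of \(k\ge2\) of the fields \(\delta X_j\), applied to \(f\), is \(O(\delta^k)=O(\mu)\). So each derivative of \(F\) of positive order along the \(W_j\) is bounded. By (b), the first and second Euclidean derivatives of \(F\) are bounded.

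The type hypothesis and the compactness of \(\partial\Omega\) give
\[
\delta\max_j|X_jf(x)|+\delta^2\max_{i,j}|[X_i,X_j]f(x)|\gtrsim\mu .
\]
Since the fields \(W_j\) and \([W_i,W_j]\) are bounded, it follows that \(|\nabla F(0)|\approx1\). Hence there is a fixed \(\rho\in(0,1/2)\) such that
\begin{equation}\label{Eqn::Flat}
F(0)=0,\qquad|\nabla F(u)-\nabla F(0)|\le\tfrac1{10}|\nabla F(0)|\quad\text{for }|u|\le\rho.
\end{equation}
Let \(e=\nabla F(0)/|\nabla F(0)|\).

\emph{Corkscrews.} By \eqref{Eqn::Flat}, \(F\) is negative on \(B^n(-\rho e/2,\rho/4)\) and positive on \(B^n(\rho e/2,\rho/4)\). By (a) and (c), the images of these balls lie in \(B(x,\delta)\), and each contains a Carnot--Carath\'eodory ball of radius \(\gtrsim\delta\).

\emph{Harnack chains.} Let \(p,q,C\) be as in Definition~\ref{Defn::NTA}, and put \(\epsilon=\min\{d_\Omega(p),d_\Omega(q)\}\). From now on constants may depend on \(C\). If \(\epsilon\) is bounded below, then \(p\) and \(q\) lie in a fixed compact connected subset of \(\Omega\), and the conclusion is clear.

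Otherwise, choose \(x\in\partial\Omega\) with \(p,q\in B(x,(C+2)\epsilon)\). By (c), we can choose \(\delta\approx\epsilon\) so that \(p=\Psi(u)\) and \(q=\Psi(v)\), with \(|u|,|v|<\rho/10\). Again by (c), \(F<0\) on Euclidean balls of radius \(\gtrsim1\) about \(u\) and \(v\). By \eqref{Eqn::Flat}, \(F(u)\) and \(F(v)\) are at most \(-c\) for some \(c\gtrsim1\).

Consider the polygonal path with vertices
\[
u,\qquad u-\rho e/2,\qquad v-\rho e/2,\qquad v.
\]
The function \(F\) decreases in the direction \(-e\), and \(-F\gtrsim1\) on the middle segment. So \(-F\gtrsim1\) along the whole path, and \(F<0\) on a neighborhood of it of radius \(\gtrsim1\). By (c), \(d_\Omega\gtrsim\delta\) along the image of the path. One more application of (c) shows that a bounded number of equally spaced points of the path map to the required chain.
\end{proof}

\section{Closed horizontal curves}

This section supplies non-characteristic domains in rank two, where clocks are not available. We find a closed horizontal curve and make it attracting for a horizontal vector field.

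\begin{theorem}\label{Thm::Torus}
Every Carnot group \(G\) of dimension \(n\ge3\) contains a smooth non-characteristic domain diffeomorphic to \(S^1\times B^{n-1}\).
\end{theorem}
\begin{proof}
For \(u\in L^2([0,1];V_1)\), let \(\gamma_u\) be the horizontal curve from the identity with control \(u\). After right translation, the derivative of \(\gamma_u(s)\) with respect to \(u\), in the direction \(v\), is
\[
I_0^s(v),\qquad\text{where }I_a^b(v)=\int_a^b\Ad_{\gamma_u(\sigma)}v(\sigma)\,d\sigma.
\]
Call \(u\) \emph{regular} if the spaces \(\Ad_{\gamma_u(\sigma)}V_1\) span \(\mathfrak g\). This is an open condition, and it makes \(u\mapsto\gamma_u(1)\) a submersion.

The span of \(\Ad_GV_1\) is an ideal containing \(V_1\), so it equals \(\mathfrak g\). By Chow's theorem there is therefore a regular \(u\) with \(\gamma_u\) closed. By density and the implicit function theorem, we may take \(u\) to be a trigonometric polynomial. Then \(\gamma_u\) is real analytic, so the spanning condition holds on every subinterval. Consequently the maps
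\[
v\mapsto(I_0^1(v),v(s)),\qquad v\mapsto(I_0^1(v),I_s^{s'}(v))\quad(0\le s<s'<1)
\]
take the trigonometric polynomials onto \(\mathfrak g\times V_1\) and \(\mathfrak g\times\mathfrak g\), respectively.

We now apply Sard's theorem twice, to finite-dimensional families of regular controls with \(\gamma_u\) closed. Since \(\dim V_1>1\), a small perturbation makes \(u\) nowhere zero. Double points can then occur only at parameters a definite distance apart. Since \(n>2\), a second perturbation removes them. We obtain a smooth embedded closed curve \(\gamma\) with a regular control \(u\).

Choose tubular coordinates \((s,y)\in(\R/\mathbb Z)\times\R^{n-1}\) with \(\gamma(s)=(s,0)\), and put \(X=\sum_ju_j(s)X_j\). Then
\[
Xs=1+O(|y|),\qquad Xy=A(s)y+O(|y|^2),\qquad X_jy=b_j(s)+O(|y|),
\]
with periodic coefficients. Let \(B(s)\) be the matrix with columns \(b_j(s)\), so that \(Bu=0\). The first variation \((\zeta,\eta)\) of \(\gamma\) in the direction \(v\) satisfies \(\eta'=A\eta+B(v-\zeta u')\). Regularity therefore implies that the system \(\eta'=A\eta+Bw\) is controllable on \([0,1]\).

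Let \(\Phi(s,\sigma)\) be the propagator of \(\eta'=A\eta\). For large \(c\), the weighted controllability Gramian
\[
\Gamma(s)=\int_s^\infty e^{-c(\sigma-s)}\Phi(s,\sigma)B(\sigma)B(\sigma)^T\Phi(s,\sigma)^T\,d\sigma,
\]
a classical device in linear control, is finite, periodic and positive definite. It satisfies
\[
\Gamma'=A\Gamma+\Gamma A^T+c\Gamma-BB^T.
\]
For \(Q=y^T\Gamma(s)^{-1}y\) this gives
\[
XQ=-cQ+|B^T\Gamma^{-1}y|^2+O(|y|^3),\qquad\sum_j(X_jQ)^2=4|B^T\Gamma^{-1}y|^2+O(|y|^3).
\]
The horizontal field \(Z=X-\sum_j(X_jQ)X_j\) thus satisfies \(ZQ\le-cQ+O(|y|^3)\). For small \(\epsilon>0\), it is transverse to the boundary of the solid torus \(\{Q<\epsilon\}\).
\end{proof}

\end{document}
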